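# STRUCTURE OF KÄHLER GROUPS: CHARACTER VARIETIES ARE LOG CALABI–YAU

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

A finitely presented group can have almost any character variety: every affine variety over $\mathbb Q$ is Zariski open in one ([KM]). For a Kähler group, the deformation spaces of reductive representations are quadratic ([GM 1], [Si 1]), and there is a hyperkähler metric ([Hi], [Fu]). These statements are local or transcendental. They leave open which algebraic varieties occur.

Reznikov [Re] treats rigid and nonrigid representations separately. For a nonrigid one he observes that the Goldman pairing attached to a class $\zeta\in H_2(\Gamma,\mathbb R)$ is nondegenerate, so that $H^2(\Gamma,\mathbb R)\neq0$. We show that the same class governs the birational geometry of the whole character variety.

Let $(X,\kappa)$ be a compact connected Kähler manifold of dimension $d$, let $\Gamma=\pi_1(X)$, and let $G$ be a complex reductive group. Put
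$$\mathcal M=\operatorname{Hom}(\Gamma,G)/\!/G,$$
with its reduced structure. Let $\zeta$ be the image of the class dual to $\kappa^{d-1}/(d-1)!$. Cup product, a trace form and evaluation on $\zeta$ define the Goldman 2-form $\Omega$.

**Main Theorem.** *Let $M$ be the normalization of an irreducible component of $\mathcal M$ of dimension $n>0$. Then $n=2m$, and $M$ has canonical singularities and logarithmic Kodaira dimension zero. Moreover, $M$ is log Calabi–Yau with maximal boundary. Precisely, there is a normal projective variety $Y\supset M$ such that:*

*(i) $\Delta=Y\setminus M$ is the support of an ample divisor;*

*(ii) the form $\theta=\Omega^m$ has divisor $-\Delta$, so that $K_Y+\Delta\sim0$, and $(Y,\Delta)$ is log canonical;*

*(iii) on a smooth birational model, $\theta$ has a nonzero $n$-fold residue at some point;*

*(iv) $Y$ is of Fano type.*

**Corollary.** *Every irreducible component of every character variety of a Kähler group is rationally connected.*

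*Examples.*

1. A group is not Kähler if a component of one of its character varieties rationally dominates a positive-dimensional variety that is not uniruled.

2. No component is isomorphic to $\mathbb C^{2m}$ with $m>0$, or to $\mathbb C^*\times(\mathbb C\setminus\{0,1\})$. These varieties are smooth, rational and symplectic, but have the wrong logarithmic Kodaira dimension.

For an algebraic representation $W$ of $G$, let $\mathcal M(W,i,k)\subset\mathcal M$ be the closed set of classes of reductive $\rho$ with $\dim H^i(X,W_\rho)\ge k$.

**Theorem 0.1.** *The Main Theorem and its Corollary hold for the irreducible components of every $\mathcal M(W,i,k)$.*

A subvariety of a torus with logarithmic Kodaira dimension zero is a translate of a subtorus ([Ii]). So for $G=\mathbb C^*$ we recover the linearity of jump loci ([GL], [Ar]), and Theorem 0.1 is a nonabelian version of that result.

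**Corollary 0.1.** *The Main Theorem holds for the character varieties of closed orientable surfaces, for every $G$. It also holds for punctured surfaces with prescribed conjugacy classes of finite order, in particular for the twisted character varieties.*

**Theorem 0.2.** *For $M$ as in the Main Theorem or Theorem 0.1, the dual boundary complex has the rational homology of $S^{n-1}$.*

For curves, the log Calabi–Yau property is a conjecture going back to Kontsevich–Soibelman and Simpson; see [KNPS], [Si 2], [MMS] and [CL, §1]. The closest earlier results concern $SL_2$ (Whang [Wh], and later work on compactifications in this rank) and $GL_r$, $SL_r$ in genus one ([MMS]). Unirationality for closed surface groups and $GL_r$, $SL_r$ is in [RBC]. I know of no earlier result of this kind for general Kähler groups in arbitrary rank.

The proof uses the energy $E$ of harmonic metrics. It solves a Monge–Ampère equation with right side $|\theta|^2$, while $\sqrt{1+E}$ is still plurisubharmonic and grows logarithmically. These facts force $\theta$ to be a logarithmic form and exclude all other logarithmic pluricanonical forms. The minimal model program does the rest.

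## 1. Harmonic bundles and the Goldman pairing

Embed $G$ in $GL_r(\mathbb C)$ so that it is stable under $\sigma(g)=(g^*)^{-1}$, and put $K=G\cap U(r)$. Points of $\mathcal M$ are conjugacy classes of reductive representations. By Corlette [Co], $\rho$ is reductive if and only if its flat bundle has a harmonic metric, that is, an equivariant harmonic map $\widetilde X\to G/K$.

Fix such a $\rho$ and such a metric. Write the flat connection as $D=\nabla+\psi$, with $\nabla$ unitary and $\psi$ a self-adjoint $\mathfrak g$-valued 1-form.

Let $U$ be an algebraic representation of $G$ with a $K$-invariant metric. On forms with values in the associated bundle, let $J$ act by $i^{p-q}$ in bidegree $(p,q)$, and put
$$D^c=J(\nabla-\psi)J^{-1}.$$
Up to a constant, this is Simpson's $D''-D'$. His Kähler identities ([Si 1], §§1–2) give the following.

**(1.1)** *The operator $D^c$ obeys the Leibniz rule, has square zero, anticommutes with $D$ and $D^*$, and has the same Laplacian as $D$.*

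Let $\mathcal H^\bullet(U)$ be the space of harmonic forms, $\pi$ the projection onto it, and $\mathsf G$ the Green operator. The cup product of $u\in\mathcal H^1(\mathfrak g)$ and $a\in\mathcal H^\bullet(U)$ is $u\cup a=\pi(u\wedge a)$.

Let $H\subset G$ be the centralizer of $\rho$. By (1.1), a flat endomorphism is killed by $D^c$, hence by $\nabla$ and $\psi$ separately. So its adjoint is flat. Therefore $H$ is $\sigma$-stable and commutes with $D$, $D^*$, $\pi$ and $\mathsf G$.

From now on take $U=\mathfrak g\oplus W\oplus W^*$, with $W=0$ in the case of the Main Theorem. It carries an antilinear isometric involution $\sigma$, equal to $a\mapsto-a^*$ on $\mathfrak g$ and exchanging $W$ with $W^*$. Extend $\sigma$ to forms by complex conjugation, and put $I=\sigma J$.

Then $I$ is an antilinear isometry, $I^2=-1$ on 1-forms, and $IDI^{-1}=D^c$. By (1.1), $I$ commutes with the Laplacian and with $\pi$. Hence
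$$I(u\cup a)=Iu\cup Ia,\qquad I(hu)=\sigma(h)Iu\quad(h\in H).\tag{1.2}$$

The Goldman pairing on $\mathcal H^1(\mathfrak g)=H^1(\Gamma,\mathfrak g_\rho)$ is the skew form
$$\Omega(u,v)=\langle\operatorname{tr}(u\smile v),\zeta\rangle=\int_X\operatorname{tr}(u\wedge v)\wedge\frac{\kappa^{d-1}}{(d-1)!}.$$
A pointwise computation in types $(1,0)$ and $(0,1)$ shows that $\Omega(u,Iv)$ is the $L^2$ product $\langle u,v\rangle$.

**Lemma 1.1.** *An $I$-invariant complex subspace $T\subset\mathcal H^1(\mathfrak g)$ has even dimension $2m$, and $|\Omega^m|=m!$ on any orthonormal basis of $T$.*

*Proof.* We have $\langle u,Iu\rangle=-\Omega(u,u)=0$, and orthogonal complements of $I$-invariant subspaces are $I$-invariant. So $T$ has an orthonormal basis $e_1,Ie_1,\dots,e_m,Ie_m$. It is a symplectic basis for $\Omega$. ∎

## 2. A geometric picture for nonrigid representations

Let $R=\operatorname{Hom}(\Gamma,G)$, with its reduced structure. Keep the reductive $\rho$ of Section 1. Choose a complement $\mathfrak m$ to the Lie algebra of $H$ in $\mathfrak g$, and put
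$$Q=\{u\in\mathcal H^1(\mathfrak g):u\cup u=0\}.$$
The next lemma is a form of results of Goldman–Millson, Simpson and Budur–Wang ([GM 1], [Si 1], [BW]).

**Lemma 2.1.** *There is an $H$-equivariant holomorphic family of flat connections $D+\alpha(u)$, for small $u\in Q$, with $\alpha(u)=u+O(|u|^2)$ and $D^*\alpha(u)=0$. Its holonomies $\rho_u$ have the following properties.*

*(1) The map $(\xi,u)\mapsto e^\xi\rho_ue^{-\xi}$ is an isomorphism of reduced germs $(\mathfrak m\times Q,0)\to(R,\rho)$.*

*(2) For every algebraic representation $V$ of $G$, the groups $H^\bullet(X,V_{\rho_u})$ are the cohomology of the complex $(\mathcal H^\bullet(V),u\,\cup)$.*

*Proof.* We use Kuranishi's construction ([GM 2]). For small $u\in\mathcal H^1(\mathfrak g)$, the equation
$$\alpha=u-\tfrac12D^*\mathsf G[\alpha,\alpha]$$
has a unique small solution, obtained by iteration. It is holomorphic and $H$-equivariant in $u$. The connection $D+\alpha$ is flat exactly when $\pi[\alpha,\alpha]=0$. Every flat connection near $D$ is carried to one of these by a gauge transformation near the identity.

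By (1.1), the iteration preserves $D^c$-closedness. So $\alpha-u$ is $D^c$-closed and orthogonal to the harmonic forms, hence $D^c$-exact. It follows that $\pi[\alpha,\alpha]=u\cup u$.

Take holonomy along loops generating $\Gamma$ and conjugate by $e^\xi$. This gives a holomorphic map on a neighbourhood of $0$ in $\mathfrak m\times\mathcal H^1(\mathfrak g)$. Its derivative is an isomorphism onto $Z^1(\Gamma,\mathfrak g_\rho)$, so it is an embedding near $0$. It sends $\mathfrak m\times Q$ into $R$. Every representation near $\rho$ is $g\rho_ug^{-1}$ with $g$ near $1$. Writing $g=e^\xi h$ with $h\in H$, and using $h\rho_uh^{-1}=\rho_{hu}$, we obtain (1).

For (2), note that $D+\alpha$ anticommutes with $D^c$, because $D^c\alpha=0$. So $\operatorname{im}D^c\subset\ker D^c$ are subcomplexes. On $\operatorname{im}D^c$, the operator $k=D^*\mathsf G$ satisfies
$$(D+\alpha)k+k(D+\alpha)=1+\alpha k+k\alpha .$$
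The right side is the identity plus a small operator of order $-1$, so it is invertible. Thus $\operatorname{im}D^c$ is acyclic. So is the quotient of all forms by $\ker D^c$, which $D^c$ identifies with $\operatorname{im}D^c$. The cohomology is therefore that of $\ker D^c/\operatorname{im}D^c=\mathcal H^\bullet(V)$, on which $D+\alpha$ acts as $u\,\cup$. ∎

**Proposition 2.2** (Geometric picture). *Let $Z$ be an irreducible component of $\mathcal M$ or of $\mathcal M(W,i,k)$. There is a smooth dense Zariski open set $Z^\circ\subset Z$ such that:*

*(1) $Z\setminus Z^\circ$ has codimension at least two;*

*(2) for each $[\rho]\in Z^\circ$ there is an $I$-invariant linear subspace $T\subset Q$, fixed pointwise by $H$, on which $u\mapsto[\rho_u]$ is a local chart of $Z^\circ$;*

*(3) $\dim Z=2m$, and $\theta=\Omega^m$ is a nowhere vanishing algebraic form on $Z^\circ$.*

*Proof.* Put $b(\rho)=\sum_j\dim H^j(X,U_\rho)$. The sets $R_b=\{\rho':b(\rho')\ge b\}$ are closed and $G$-invariant. Partition $\mathcal M$ by the value $b(\rho)$ and the conjugacy class of the centralizer, both taken at a reductive representative. By Luna [Lu] there are finitely many pieces, all locally closed. Call their connected components *strata*.

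Fix a reductive $\rho$, let $b=b(\rho)$, and put
$$N=\{u\in\mathcal H^1(\mathfrak g):u\cup\mathcal H^\bullet(U)=0\}.$$
This is a linear subspace of $Q$. By Lemma 2.1, the germ of $R_b$ at $\rho$ is $\mathfrak m\times N$. So $R_b$ is smooth along the closed orbit of $\rho$, with normal space $N$.

Apply Luna's slice theorem to $R_b$. The stratum $S$ through $[\rho]$ is smooth, with tangent space $T=N^H$. Near $\rho$, the fixed set $R_b^H$ consists of reductive representations with centralizer $H$ and maps submersively onto $S$. In particular, $u\mapsto[\rho_u]$ for $u\in T$ is a chart of $S$.

The cup product formula on group cocycles defines an algebraic 2-form on $R_b^H$, which is the pullback of $\Omega$. So $\Omega$ is algebraic on $S$. By (1.2), $T$ is $I$-invariant. By Lemma 1.1, every stratum has even dimension and $\Omega$ is nondegenerate on it.

It remains to show that $Z$ is a union of strata. We may assume that $Z$ is a component of a jump locus, since $k=0$ gives $\mathcal M$. Then $Z$ is the image of an irreducible component $\widehat Z$ of the corresponding locus in $R$. Every point of $Z$ has a reductive representative $\rho\in\widehat Z$.

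By Lemma 2.1, the germ of that locus at $\rho$ is $\mathfrak m\times Q'$, where $Q'\subset Q$ is a cone invariant under translation by $N$. So $Q'$ is the product of $N$ with a cone, and every branch of the germ contains $\mathfrak m\times N$. Hence $Z$ contains a neighbourhood of $[\rho]$ in $S$. Thus $Z\cap S$ is open and closed in $S$.

Let $Z^\circ$ be the dense stratum of $Z$. The other strata in $Z$ have smaller even dimension, which gives (1). ∎

*Remark.* For subvarieties of a smooth hyperkähler manifold, even-dimensionality of this kind belongs to Verbitsky's theory of trianalytic subvarieties ([Ve]).

## 3. Energy, I: a Monge–Ampère equation

Define $E:\mathcal M\to[0,\infty)$ by $E([\rho])=\|\psi\|^2$, computed with a harmonic metric. This is the minimum of $\|\psi\|^2$ over all metrics.

A symmetric generating set of $\Gamma$ embeds $R$ as a closed subset of a vector space of tuples of matrices. Homogeneous generators $z_1,\dots,z_l$ of the $G$-invariant polynomials on that space give a closed embedding $z:\mathcal M\to\mathbb C^l$. We write $f\asymp g$ if $f/g$ lies between two positive constants.

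**Lemma 3.1.** *The function $E$ is continuous, and $\sqrt{1+E}\asymp\log(2+|z|)$.*

*Proof.* For reductive $\rho$, let $\mu$ be the least Hilbert–Schmidt norm of a conjugate of the tuple $\rho$. Then
$$\mu\asymp\max_j|z_j|^{1/\deg z_j}.$$
One inequality is trivial. The other follows from homogeneity and compactness, since a nonzero minimal vector has a closed orbit and so is not in the null cone ([KN]). It therefore suffices to compare $\sqrt{1+E}$ with $\log(2+\mu)$.

Up to additive and multiplicative constants, $\log\|\rho\|$ is the largest displacement of the base point $o\in G/K$ by a generator. The Bochner inequality of [ES] and the mean value inequality on $X$ give
$$\sup|\psi|^2\le CE,$$
with $C$ independent of $\rho$. Conjugate $\rho$ so that the harmonic map sends a fixed point of $\widetilde X$ to $o$. We obtain $\log(2+\mu)\le C\sqrt{1+E}$.

Conversely, choose $\rho$ of norm $\mu$. Lift a fixed triangulation of $X$, and send its vertices equivariantly to the orbit of $o$, with fixed orbit representatives going to $o$. Extend over the simplices by geodesic coning. By nonpositive curvature, this map is $C\log(2+\mu)$-Lipschitz. So $\sqrt E\le C\log(2+\mu)$.

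Finally, let $[\rho_j]\to[\rho]$. The energies are bounded, so the harmonic maps, normalized as above, are uniformly Lipschitz. By elliptic estimates, every subsequence has a further subsequence along which the representations converge and the maps converge smoothly on compact sets. The limit map is harmonic. So the limit representation is reductive, and hence conjugate to $\rho$. Therefore $E([\rho_j])\to E([\rho])$. ∎

**Lemma 3.2.** *The function $E$ is smooth on $Z^\circ$. For a tangent vector $u\in T$ at $[\rho]$,*
$$\partial E(u)=\langle u,\psi\rangle,\qquad\partial\bar\partial E(u,\bar u)=\tfrac12\|u\|^2 .$$

*Proof.* Use the chart $D+\alpha(u)$, $u\in T$, and write metrics as $h_0e^\xi$, where $h_0$ is harmonic for $D$. At $u=0$, the Hessian of the energy in $\xi$ is a positive multiple of $\|D\xi\|^2$. Its kernel is tangent to the $H$-orbit of $h_0$.

The implicit function theorem gives a smooth family $\xi(u)$ of critical points on the orthogonal complement of this kernel. All the connections $D+\alpha(u)$ are $H$-invariant, so these points are critical in all directions. They are thus harmonic metrics, and $E$ is smooth.

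The harmonic equation is $\nabla^*\psi=0$. Its linearization in $\alpha$ is the self-adjoint part of $D^*\alpha$, which vanishes. So $\xi(u)=O(|u|^2)$, and $E$ agrees to second order with the energy of the fixed metric $h_0$. That energy is
$$\|\psi+\tfrac12(\alpha+\alpha^*)\|^2=\|\psi\|^2+2\operatorname{Re}\langle\alpha,\psi\rangle+\tfrac12\operatorname{Re}\langle\alpha,\alpha^*\rangle+\tfrac12\|\alpha\|^2 .$$
The two middle terms are real parts of holomorphic functions of $u$. Both formulas follow. ∎

Write $dd^c=i\partial\bar\partial$ and $|\theta|^2=i^{n^2}\theta\wedge\bar\theta$, where $n=\dim Z$.

**Proposition 3.3.** *On $Z^\circ$ the function $\phi=\sqrt{1+E}$ is plurisubharmonic, and*
$$(dd^c\phi^2)^n=c\,|\theta|^2$$
*for a constant $c>0$.*

*Proof.* The equation follows from Lemmas 1.1 and 3.2. By Cauchy–Schwarz, $|\partial E(u)|^2\le E\|u\|^2$. Hence
$$\partial\bar\partial\phi(u,\bar u)=\frac1{4\phi}\Big(\|u\|^2-\frac{|\partial E(u)|^2}{1+E}\Big)\ge0.\qquad∎$$

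*Remark.* That $E$ is a Kähler potential for the $L^2$ metric goes back to Hitchin [Hi]. What we shall exploit is that its square root is still plurisubharmonic and has logarithmic growth.

## 4. Energy, II: logarithmic forms

Let $M$ be a normal affine variety of dimension $n>0$, with a finite map $z:M\to\mathbb C^l$. Let $M^\circ$ be a smooth open subset whose complement has codimension at least two.

By Hironaka's theorem there is a smooth projective $\overline M$ with a simple normal crossings divisor $B$ such that:

- $\widetilde M=\overline M\setminus B$ is a resolution of $M$, isomorphic to it over $M^\circ$;
- $z$ extends to a morphism $\overline M\to\mathbb P^l$.

The pullback $A$ of the hyperplane at infinity is base point free and big, and its support is $B$.

**Proposition 4.1.** *Let $\theta$ be a nowhere vanishing algebraic $n$-form on $M^\circ$. Let $\phi\asymp\log(2+|z|)$ be a continuous function on $M$. Suppose that on $M^\circ$ it is smooth and plurisubharmonic, and that $(dd^c\phi^2)^n=c|\theta|^2$ with $c>0$. Then:*

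*(1) $\theta\in H^0(\overline M,K_{\overline M}+B)$;*

*(2) $\theta$ has a nonzero $n$-fold residue at some $n$-fold point of $B$;*

*(3) $H^0(\overline M,k(K_{\overline M}+B))=\mathbb C\,\theta^{\otimes k}$ for all $k\ge1$.*

*Proof.* We work on $\widetilde M$. There $\phi$ is a continuous exhaustion. It is plurisubharmonic, since it is so outside a proper analytic subset. Put $\omega=dd^c\phi^2$. On $M^\circ$ this form is positive definite, and
$$i\partial\phi\wedge\bar\partial\phi\le\tfrac12\omega.\tag{4.1}$$
Products of currents are taken in the sense of Bedford–Taylor [BT]. For locally bounded potentials they put no mass on proper analytic subsets. So all the integrals below can be computed on $M^\circ$.

*Step 1: monotonicity.* Let $\beta$ be a smooth closed positive $(n-j,n-j)$-form on $\widetilde M$. We claim that
$$\int_{\phi<t}\beta\wedge\omega^j=(2t)^j\int_{\phi<t}\beta\wedge(dd^c\phi)^j.\tag{4.2}$$
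This is a case of Demailly's formula for generalized Lelong numbers ([De]). To prove it, put
$$\phi_t=\begin{cases}\phi^2/2t,&\phi\le t,\\ \phi-t/2,&\phi\ge t.\end{cases}$$
This is a convex increasing $C^{1,1}$ function of $\phi$, and it differs from $\phi$ by a constant outside a compact set. By Stokes, the measures $\beta\wedge(dd^c\phi_t)^j$ and $\beta\wedge(dd^c\phi)^j$ have the same mass on $\{\phi\le t\}$.

Both measures are absolutely continuous, and $\{\phi=t\}$ is a null set for all but countably many $t$. This proves (4.2) for such $t$, and then for all $t$ by left continuity.

The integral on the right of (4.2) increases with $t$. So if $\beta\ne0$, then for large $t$
$$\int_{\phi<t}\beta\wedge\omega^j\ge c_\beta\,t^j,\qquad c_\beta>0.\tag{4.3}$$

*Step 2: volume growth.* Put $\ell=\log(1+|z|^2)$. Choose $a$ so large that $a\ell-\phi\to+\infty$ at infinity. Given $t$, choose $b$ so large that $\max(\phi,a\ell-b)=\phi$ on $\{\phi\le t\}$. This maximum equals $a\ell-b$ outside a compact set. By Stokes,
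$$\int_{\phi<t}(dd^c\phi)^n\le a^n\int_{\widetilde M}(dd^c\ell)^n .$$
The right side is finite, since $dd^c\ell$ is the pullback of the Fubini–Study form. Together with (4.2) and (4.3) for $\beta=1$, this gives
$$\int_{\phi<t}|\theta|^2\asymp t^n\qquad(t\text{ large}).\tag{4.4}$$

*Step 3: poles of $\theta$.* The rational form $\theta$ is locally square integrable on $\widetilde M$, so it is regular there. Near a point where $B=\{w_1\cdots w_j=0\}$, we have
$$\phi\asymp\sum_{i\le j}\log(1/|w_i|).$$
A pole of order at least two along a component of $B$ would make the integral in (4.4) grow exponentially. This proves (1).

In the same chart, a section $\eta$ of $k(K_{\overline M}+B)$ satisfies $\int_{\phi<t}|\eta|^{2/k}=O(t^j)$. At an $n$-fold point, write
$$\theta=g\,\frac{dw_1}{w_1}\wedge\dots\wedge\frac{dw_n}{w_n}.$$
If $g(0)=0$, then $|g|^2\le C\sum|w_i|^2$, and the chart contributes only $O(t^{n-1})$ to (4.4). Finitely many charts cover $\overline M$, so (2) follows.

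*Step 4: there are no other forms.* Let $\eta=f\theta^{\otimes k}$ be a section of $k(K_{\overline M}+B)$. The function $f$ is regular on $M^\circ$, hence on $M$ by normality. Suppose it is not constant, and put
$$h=\log(1+|f|^2).$$
Since $0\le h\le C(1+|f|^{2/k})$, Step 3 gives
$$\int_{\phi<t}h\,\omega^n=O(t^n).\tag{4.5}$$

Let $\chi=\max(t^2-\phi^2,0)^2$. It has compact support. It is a difference of continuous plurisubharmonic functions, because $\chi+2t^2\phi^2$ is a convex increasing function of $\phi^2$. On $M^\circ$ it is $C^{1,1}$, and where $\phi<t$ the inequality (4.1) gives
$$dd^c\chi=8\phi^2\,i\partial\phi\wedge\bar\partial\phi-2(t^2-\phi^2)\,\omega\le4t^2\omega .$$
Integrating by parts and using (4.5), we get
$$\int\chi\,dd^ch\wedge\omega^{n-1}=\int h\,dd^c\chi\wedge\omega^{n-1}\le4t^2\int_{\phi<t}h\,\omega^n=O(t^{n+2}).$$

On the other hand, $\chi\ge t^4/2$ on $\{\phi<t/2\}$. By (4.3) with $\beta=dd^ch\ne0$, the left side is at least a positive multiple of $t^4\cdot t^{n-1}=t^{n+3}$. This contradiction proves (3). ∎

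## 5. Proof of the Main Theorem and of Theorem 0.1

Let $M$ be the normalization of $Z$, and let $M^\circ=Z^\circ$. By Proposition 2.2, Lemma 3.1 and Proposition 3.3, the hypotheses of Proposition 4.1 hold. This already gives (iii), the evenness of $n$, and logarithmic Kodaira dimension zero.

We use two results of [BCHM] (Theorem 1.2 and Corollary 3.9.2) about a projective $\mathbb Q$-factorial klt pair $(V,P)$ with rational boundary.

- If $P$ is big and $K_V+P$ is pseudoeffective, there is a log terminal model, and on it the log canonical divisor is semiample.
- If $K_V+P$ is big, there is a log canonical model.

In both cases the map to the model is a birational contraction, which means that its inverse contracts no divisor. A subscript will denote the pushforward of a divisor to a model.

*Step 1: removing the superfluous divisors.* Put
$$F=\operatorname{div}\theta+B.$$
By Proposition 4.1, $F$ is effective and $h^0(kF)=1$ for all $k\ge1$. It does not meet $M^\circ$, so no prime divisor of $M$ is a component of $F$.

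Take a general $A'\in|A|$ and a small rational $\varepsilon>0$, and put
$$P=B-\varepsilon A+\varepsilon A'.$$
Since $A$ has support $B$, the pair $(\overline M,P)$ is klt. Moreover, $P$ is big and $K_{\overline M}+P\sim_{\mathbb Q}F$.

Let $\overline M\dashrightarrow V$ be a log terminal model. The divisor $K_V+P_V$ is semiample of Iitaka dimension zero, so $K_V+P_V\sim_{\mathbb Q}0$. The effective divisor $F_V$ is therefore zero, that is,
$$\operatorname{div}_V\theta=-B_V.\tag{5.1}$$
Every contracted divisor lies in the stable base locus of $K_{\overline M}+P$, hence in $F$. So every prime divisor of $M$ survives on $V$.

*Step 2: recovering $M$.* The divisor $A_V$ is big and has support $B_V$. For small rational $\delta>0$, the pair $(V,P_V+\delta A_V)$ is klt, and its log canonical divisor is $\mathbb Q$-linearly equivalent to $\delta A_V$. Let
$$Y=\operatorname{Proj}\bigoplus_{k\ge0}H^0(V,kA_V)$$
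be its log canonical model. Then $A_Y$ is ample, with support $\Delta=B_Y$.

The ring of the affine variety $Y\setminus\Delta$ is $\bigcup_kH^0(V,kA_V)$. It consists of the rational functions with no pole along any prime divisor of $V$ outside $B_V$. All these divisors come from $\widetilde M$, and they include every prime divisor of $M$. So the ring is $\mathcal O(M)$, and $Y\setminus\Delta=M$. This proves (i). Pushing (5.1) forward gives $\operatorname{div}_Y\theta=-\Delta$.

*Step 3: singularities.* Since $\operatorname{div}_Y\theta+\Delta=0$, the log discrepancy of a divisor $L$ over $(Y,\Delta)$ is
$$1+\operatorname{ord}_L\theta .$$
This is nonnegative, because $\theta$ is a logarithmic form on $(\overline M,B)$. So $(Y,\Delta)$ is log canonical, which completes (ii).

If the centre of $L$ meets $M$, the log discrepancy is at least $1$, because $\theta$ is regular on $\widetilde M$. So $M$ has canonical singularities.

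Subtracting $\varepsilon A_Y$ from $\Delta$ strictly increases every log discrepancy with centre in $\Delta$. Hence $(Y,\Delta-\varepsilon A_Y)$ is klt, and
$$-(K_Y+\Delta-\varepsilon A_Y)\sim_{\mathbb Q}\varepsilon A_Y$$
is ample. This is (iv). ∎

*Proof of the Corollary.* A projective variety carrying a klt pair with ample anti-log-canonical divisor is rationally connected ([Zh]). The component is birational to $Y$. ∎

*Remark.* By Proposition 4.1(3), the line $\mathbb C\theta$ depends only on the variety $M$. So it depends only on $\Gamma$, $G$ and the component, although $\zeta$ was defined by a Kähler class.

## 6. The boundary: proof of Theorem 0.2

The dual boundary complex of $M$ is the dual complex $\mathcal D$ of $B$. Since $\overline M$ is rationally connected, $H^j(\overline M,\mathcal O)=0$ for $j>0$.

Write $B=(B-\varepsilon A)+\varepsilon A$. The first summand is a klt boundary and the second is nef and big. Kawamata–Viehweg vanishing gives $H^j(K_{\overline M}+B)=0$ for $j>0$. By Serre duality and Proposition 4.1, $H^j(\mathcal O(-B))$ vanishes for $j<n$ and is one-dimensional for $j=n$.

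Now use the sequence $0\to\mathcal O(-B)\to\mathcal O\to\mathcal O_B\to0$. As $n\ge2$, it shows that $H^j(B,\mathcal O_B)$ is $\mathbb C$ for $j=0$ and $j=n-1$, and is zero otherwise. For a projective simple normal crossings variety, $H^j(\mathcal D,\mathbb C)$ injects into $H^j(B,\mathcal O_B)$ ([Ko], Lemma 3.63). It remains to show that $H_{n-1}(\mathcal D,\mathbb C)\ne0$.

The $n$-fold residues of $\theta$ define an $(n-1)$-chain of $\mathcal D$. It is a cycle, by the residue theorem on each one-dimensional stratum of $B$. It is nonzero by Proposition 4.1(2). Since $\dim\mathcal D=n-1$, it is not a boundary. ∎

*Remark.* For general results on dual complexes of Calabi–Yau pairs see [KX]. For curves, the geometric $P=W$ conjecture predicts a homotopy sphere, identified with the sphere at infinity in the Hitchin base. See [Si 2], [MMS] and [Su] for known cases. That stronger statement is not proved here.

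## 7. Surface groups: proof of Corollary 0.1

Closed orientable surface groups are Kähler. For punctured surfaces, let the prescribed classes have orders $n_1,\dots,n_s$, and consider
$$\Gamma=\Big\langle a_i,b_i,c_j\ \Big|\ \prod_i[a_i,b_i]\prod_jc_j=1,\ c_j^{n_j}=1\Big\rangle .$$
This is the fundamental group of an elliptic surface with positive Euler number and multiple fibres of multiplicities $n_j$. Such a surface has even first Betti number and is Kähler ([FM], Chapters I–II).

The elements of $G$ of order dividing $n_j$ form finitely many closed conjugacy classes. So prescribing the classes of the $c_j$ selects a union of connected components of $\mathcal M$, and the Main Theorem applies. One puncture with a central class gives the twisted character varieties. ∎

*Remark.* This argument does not cover conjugacy classes of infinite order.
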